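\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Qb}{{\mathbb Q}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\Kb}{{\mathbb K}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\m}{{\rm m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hinf}{{\underline{h}}}
\newcommand{\betti}{\beta_1^{(2)}}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\supp}{supp}
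\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Entropy, $\ell^2$-Betti numbers, and orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated nonamenable sofic group whose first $\ell^2$-Betti number vanishes. We show that every measurable cocycle from a Bernoulli action of $G$ to a countable residually finite-solvable group is cohomologous to a homomorphism. For these targets this gives the conjectured implication from vanishing of the first $\ell^2$-Betti number to Bernoulli cocycle superrigidity. If $G$ is itself residually finite-solvable, it follows that entropy classifies its Bernoulli actions up to orbit equivalence. We also show that Shannon orbit equivalence preserves the entropy of free ergodic entropy regular actions of residually finite groups with property (T). Both proofs replace a sofic approximation by a finite cover on which cocycles have little room to vary.
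\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Whether the orbits of a Bernoulli action remember its entropy depends on the acting group. They do not when the group is amenable \cite{OrnWei80} or free \cite{Bow11}. On the other hand, Popa showed that if the group has property (T), or is a nonamenable product of two infinite groups, then every cocycle from a Bernoulli action to a countable group is cohomologous to a homomorphism \cite{Pop07,Pop08}. An orbit equivalence between two Bernoulli actions can then be straightened to a conjugacy, so that for sofic groups it preserves entropy \cite{Bow10}. Popa's theorem has been extended to $L^2$-rigid groups \cite{PetSin12} and to nonamenable inner amenable groups \cite{Tuc20}, and its conclusion is invariant under measure equivalence \cite{BowTuc18}.

A second line of work restricts the orbit equivalence instead. Austin proved that integrable orbit equivalence preserves entropy for finitely generated amenable groups \cite{Aus16}. Kerr and Li treated Shannon orbit equivalence for groups with a suitable w-normal amenable subgroup \cite{KerLi19}, and bounded orbit equivalence for uniquely ergodic entropy regular actions of product groups \cite{KerLi20}.

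As is emphasized in \cite{KerLi20}, the groups occurring in the two lines of work have a common feature, namely that $\betti(G)=0$. Peterson and Sinclair showed that this condition is necessary for Bernoulli cocycle superrigidity when the circle is allowed as a target \cite{PetSin12}. That it should be sufficient for nonamenable groups is a conjecture usually attributed to Popa. The superrigidity theorems just cited all draw on further structure, and Kerr and Li point out that they do not even cover $\Zb\wr F_2$. The difficulty is that $\betti(G)=0$ is a statement about linear square-summable cocycles, while a measurable cocycle with discrete values has no derivative to which it could be applied.

Our main result gets around this difficulty for all finitely generated sofic groups and a large class of targets. Call a group {\it residually finite-solvable} if its homomorphisms to finite solvable groups separate its elements. Examples are free groups, right-angled Artin groups, polycyclic groups, and all residually finite $p$-groups. Every finitely generated linear group has a finite-index subgroup of this kind.

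\begin{theoremi}\label{T-A}
Let $G$ be a finitely generated nonamenable sofic group with $\betti(G)=0$, and let $G\acts(X,\mu)$ be a Bernoulli action. Then every measurable cocycle from $G\times X$ to a countable residually finite-solvable group is cohomologous to a homomorphism.
\end{theoremi}

No integrability or continuity is required of the cocycle, and so the following consequence concerns arbitrary orbit equivalences.

\begin{theoremi}\label{T-B}
Let $G$ be as in Theorem~\ref{T-A}.
\begin{enumerate}
\item Suppose that a nontrivial Bernoulli action of $G$ is orbit equivalent to a free p.m.p.\ action of a countable residually finite-solvable group $H$. If $G$ has no nontrivial finite normal subgroup, or if the action of $H$ is mixing, then the actions are conjugate via an isomorphism $G\to H$.
\item If $G$ is residually finite-solvable, then two nontrivial Bernoulli actions of $G$ are orbit equivalent if and only if their bases have the same Shannon entropy.
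\end{enumerate}
\end{theoremi}

Part (ii) applies for instance to $\Zb\wr F_2$ and to the free-by-cyclic groups $F_n\rtimes\Zb$ with $n\geq2$ (see \cite{Luc02} for their $\ell^2$-Betti numbers). Free groups show that the hypothesis on $\betti$ cannot be dropped from either theorem. By Zhao's recent theorem on uniqueness of Cartan subalgebras \cite{Zha26}, one may replace orbit equivalence in (ii) by isomorphism of the von Neumann algebra crossed products.

The proof of Theorem~\ref{T-A} exploits the fact that a Bernoulli action can be modelled on every sofic approximation, which leaves us free to choose one. The main case is that of the target $\Zb/p$. Here we want an approximation on which there are subexponentially many cohomology classes modulo $p$. The hypothesis controls only rational cohomology, and the comparison between the two is a well-known problem \cite{ErsLuc14,GabSew15}. We do not try to make this comparison on a given approximation. We show instead that an excess of classes modulo $p$ can always be reduced by a definite amount by passing to an abelian cover built from those same classes. On a nearly optimal approximation the class of the modelled cocycle then has negligible entropy. A spectral argument converts this into a uniform estimate on the effect of resampling coordinates, from which one concludes by Popa's method.

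The idea of improving an approximation by taking covers also applies to actions other than Bernoulli ones. Property (T) is the second source of superrigidity in Popa's work, alongside products, and we obtain for it a counterpart of the main theorem of \cite{KerLi20}. Write $h_\mu(\cdot)$ and $\hinf_\mu(\cdot)$ for the maximum and the infimum of the sofic entropy over all sofic approximation sequences. An action is {\it entropy regular} if they coincide.

\begin{theoremi}\label{T-C}
Let $G$ be an infinite sofic group with property (T) and $H$ a countable residually finite group. Let $G\acts(X,\mu)$ and $H\acts(Y,\nu)$ be free ergodic p.m.p.\ actions which are Shannon orbit equivalent. Then
\[
h_\nu(H\acts Y)\geq\hinf_\mu(G\acts X).
\]
In particular, Shannon orbit equivalent free ergodic entropy regular actions of infinite residually finite groups with property (T) have the same entropy.
\end{theoremi}

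The last statement covers the free ergodic algebraic actions whose entropy Hayes identified with the logarithm of a Fuglede--Kadison determinant \cite{Hay16}. The proof adapts the construction by which Hutchcroft and Pete showed that groups with property (T) have cost one \cite{HutPet20}. That construction deletes percolation clusters independently, an operation which need not be available on finite models. We use pairs of microstates to build covers on which enough of it can be carried out.

Theorem~\ref{T-A} does not settle the conjecture. It says nothing about nonsofic groups or nondiscrete targets, and the restriction on the target prevents us from deducing full orbit equivalence superrigidity. The reduction in Section~\ref{SS-proofs} shows that, to reach all residually finite targets, it would remain only to treat the nonabelian finite simple groups.

Section~\ref{S-prelim} fixes notation. In Section~\ref{S-covers} we construct the approximations with few cocycles modulo $p$. These are used in Section~\ref{S-Bernoulli} to prove Theorems~\ref{T-A} and \ref{T-B}. Section~\ref{S-T}, which is independent of the preceding two, contains the proof of Theorem~\ref{T-C}.

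\section{Preliminaries}\label{S-prelim}

\subsection{Basic notation and terminology}

Throughout, $G$ is an infinite group with a finite generating set $S$, and $H$ is a countable group. We let $F$ be the free group on $S$ and $N$ the kernel of $F\to G$, and we use the same letter for an element of $F$ and its image in $G$. The uniform probability measure on a finite set is written $\m$. Shannon entropy and mutual information are written $\mathrm{H}$ and $\mathrm{I}$.

\subsection{Cocycles and orbit equivalence}

A {\it cocycle} for a p.m.p.\ (probability-measure-preserving) action $G\acts Z$ is a measurable map $c:G\times Z\to H$ with $c(fg,z)=c(f,gz)c(g,z)$ a.e. An {\it intertwiner} of cocycles $c$ and $c'$ is a measurable $\sigma:Z\to H$ such that
\[
\sigma(gz)=c(g,z)\sigma(z)c'(g,z)^{-1}\quad\text{a.e.}
\]
If one exists the cocycles are {\it cohomologous}. A cocycle {\it untwists} if it is cohomologous to a homomorphism. The following is the discrete case of a lemma of Popa \cite{Pop07}.

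\begin{lemma}\label{L-mixing}
Let $G\acts Z$ and $G\acts Z'$ be p.m.p.\ actions such that $G\acts Z\times Z'\times Z'$ is ergodic, and let $c,c'$ be cocycles on $Z$. Then an intertwiner of $c$ and $c'$ over $Z\times Z'$ is a.e.\ a function of the first coordinate.
\end{lemma}

\begin{proof}
The set $\{(z,z_1,z_2):\sigma(z,z_1)=\sigma(z,z_2)\}$ is invariant, and it has positive measure because $H$ is countable. Hence it is conull.
\end{proof}

Given an orbit equivalence of free p.m.p.\ actions of $G$ and $H$, we identify the two spaces by means of it and define cocycles $\kappa$ and $\lambda$ by $gx=\kappa(g,x)x$ and $hx=\lambda(h,x)x$. The orbit equivalence is {\it Shannon} if all of the random variables $\kappa(g,\cdot)$ and $\lambda(h,\cdot)$ have finite Shannon entropy.

\subsection{Bernoulli actions and resampling}\label{SS-resampling}

Let $(X_0,\mu_0)$ be a standard probability space. The Bernoulli action on $(X,\mu)=(X_0^G,\mu_0^G)$ is given by $(gx)_f=x_{g^{-1}f}$. A {\it cylinder function} is a measurable function of finitely many coordinates.

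For $t\in[0,1]$, a {\it $t$-resampled pair} of labellings of a set is obtained as follows. Independently at each point, with probability $1-t$ we assign one $\mu_0$-random label to both labellings, and with probability $t$ we assign two independent ones. Write $\mu^t$ for the resulting measure on $X\times X$. Its marginals are $\mu$, and $G\acts(X\times X,\mu^t)$ is again Bernoulli. We use three standard facts.
\begin{enumerate}
\item[(R1)] If $\phi$ is a measurable map from $X$ to a countable set, then $\mu^t\{\phi(x)\neq\phi(y)\}$ is continuous in $t$ and vanishes at $t=0$. This is clear for cylinder functions and follows in general by approximation.
\item[(R2)] If $\phi$ takes values in a finite abelian group, then $0$ is a most likely value of $\phi(x)-\phi(y)$ under $\mu^t$. Indeed $x$ and $y$ are i.i.d.\ once we condition on the positions and values of the shared labels, so that the Cauchy--Schwarz inequality applies.
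\item[(R3)] Put $\Delta=\sum_{s\in S}(2-s-s^{-1})$. If $G$ is nonamenable there is a $\lambda_0>0$ such that the spectrum of $\Delta$ on $\ell^2(G)$ lies in $(\lambda_0,\infty)$. The Koopman representation of a Bernoulli action on the complement of the constants embeds in a multiple of the regular representation, and so every measurable $A\subseteq X\times X$ satisfies
\[
\lambda_0\,\mu^t(A)(1-\mu^t(A))\leq\sum_{s\in S}\mu^t(A\triangle s^{-1}A).
\]
\end{enumerate}

\subsection{Sofic approximations and cochains}\label{SS-sofic}

We regard a {\it sofic approximation sequence} for $G$ as a sequence of finite $F$-sets $V_k$ such that the proportion of points fixed by $f\in F$ tends to $1$ if $f\in N$ and to $0$ otherwise. For a self-adjoint matrix over $\Rb F$, the eigenvalue counting measures on $V_k$, divided by $|V_k|$, converge weakly to the spectral measure on $\ell^2(G)$, since the moments converge.

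Let $V$ be a finite $F$-set and $A$ an abelian group. A {\it cochain} is a map $w:S\times V\to A$. It extends uniquely to $F\times V$ so that $w(fg,v)=w(f,gv)+w(g,v)$. For a finite set $R\subseteq N$ put
\begin{align*}
\cC_R(V)&=\{(r,v)\in R\times V: rv=v\},\\
Z_R(V,A)&=\{w\in A^{S\times V}: w\text{ vanishes on }\cC_R(V)\}.
\end{align*}
The group $Z_R(V,A)$ contains the {\it coboundaries} $\nabla u(f,v)=u(fv)-u(v)$, where $u\in A^V$. Over a field the coboundaries have dimension $|V|$ minus the number of orbits. As $G$ is infinite, this is $(1-o(1))|V_k|$ along a sofic approximation sequence.

A cochain $w$ with values in a finite $A$ defines a {\it cover} $V\times_wA$, which is the set $V\times A$ with the action $f(v,a)=(fv,a+w(f,v))$. If $w\in Z_R(V,A)$, then an element of $R$ fixes $(v,a)$ exactly when it fixes $v$.

\subsection{Sofic measure entropy}\label{SS-entropy}

Let a countable group act continuously on a compact metric space $(X,\rho)$, preserving $\mu$, and let $\Pi$ be a sofic approximation sequence with underlying sets $V_k$. Write $\rho_2$ and $\rho_\infty$ for the normalized $\ell^2$ and the uniform distance on $X^{V_k}$. A sequence of nonempty finite sets $\Phi_k\subseteq X^{V_k}$ is {\it admissible} if for every choice of $\varphi_k\in\Phi_k$ we have $(\varphi_k)_*\m\to\mu$ and $\rho_2(\varphi_k\circ g,g\circ\varphi_k)\to0$ for all group elements $g$.

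By the point-map description of entropy \cite{KerLi13}, \cite[Chapter~10]{KerLi16} and a diagonal argument, the entropy with respect to $\Pi$ is the supremum of the real numbers $a$ with the following property: for some $\eps>0$ there is, along some subsequence, an admissible sequence of $(\rho_2,\eps)$-separated sets with $|\Phi_k|\geq e^{a|V_k|}$. The same value is obtained with $\rho_\infty$ in place of $\rho_2$.

\section{Cocycles modulo $p$ on finite covers}\label{S-covers}

Fix a prime $p$. The object of this section is the following theorem, which is the only point at which the $\ell^2$-Betti number enters the proof of Theorem~\ref{T-A}.

\begin{theorem}\label{T-few}
Suppose that $G$ is sofic, and let $\gamma>1+\betti(G)$. Then there are a finite set $R\subseteq N$ and a sofic approximation sequence $\{V_k\}$ such that $\dim Z_R(V_k,\Fb_p)\leq\gamma|V_k|$ for all $k$.
\end{theorem}

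Gaboriau and Seward studied these dimensions through the sofic entropy of $\Fb_p^G/\Fb_p$. They bounded it below in terms of $1+\betti(G)$ and above in terms of the maximal cost of $G$ \cite{GabSew15}.

\subsection{A lemma on polynomial matrices}

Let $\Kb$ be an algebraic closure of $\Fb_p$. The factorization in the next proof is a known device from algebraic complexity, see \cite[Section~3]{EGOW17} and compare \cite{CohMos21}.

\begin{lemma}\label{L-poly}
Let $M(a)$ be a matrix whose entries are polynomials of degree less than $q$ in $a\in\Kb^m$. Let $u(a)$ be a vector of polynomials with $u(0)=0$. If $M(a)u(a)\neq0$ for all $a\neq0$, then $\rank M(a)\geq m/q$ for some $a$.
\end{lemma}

\begin{proof}
Let $r$ be the maximum rank, attained at $a^0$. It is also the rank of $M$ over the field of rational functions. Choose an $r\times r$ submatrix which is invertible at $a^0$, and let $W$ consist of the corresponding $r$ rows of $M$. Then $M=UW$, where $U$ is the product of the corresponding $r$ columns of $M$ with the inverse of the submatrix. The entries of $U$ are formal power series in $a-a^0$.

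Write $W=\sum_{j<q}W_j$ with $W_j$ homogeneous of degree $j$ in $a-a^0$, and let $U_{<i}$ be the part of $U$ of degree less than $i$. Keeping only terms of degree less than $q$ in $M=UW$, we obtain the polynomial identity
\[
M=\sum_{j<q}U_{<q-j}W_j .
\]
The $qr$ polynomial equations $W_j(a)u(a)=0$, $0\leq j<q$, therefore have $0$ as their only common solution in $\Kb^m$. Krull's height theorem gives $m\leq qr$.
\end{proof}

\subsection{Reducing the dimension by a cover}

Let $V$ be a finite $F$-set, $R\subseteq N$ a finite set, and $q>1$ a power of $p$. Put $\cC=\cC_R(V)$, and let $J_0:\Fb_p^{S\times V}\to\Fb_p^{\cC}$ be evaluation of cochains on $\cC$.

Given $w\in Z_R(V,\Zb/q)$, lift it to an integral cochain $\tilde w$. The restriction of $\tilde w$ to $\cC$ is divisible by $q$. The class of $(\tilde w|_\cC)/q$ in the cokernel of $J_0$ is the {\it Bockstein} $\beta(w)$. It is independent of the lift and additive in $w$, and it vanishes exactly when $w$ lifts to $Z_R(V,\Zb/pq)$. The kernel of the reduction map $Z_R(V,\Zb/pq)\to Z_R(V,\Zb/q)$ is isomorphic to $Z_R(V,\Zb/p)$, and so
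\begin{equation}\label{E-kernel}
|\ker\beta|=|Z_R(V,\Zb/pq)|\,/\,|Z_R(V,\Zb/p)| .
\end{equation}

\begin{lemma}\label{L-cover}
Suppose that $w_1,\dots,w_m\in Z_R(V,\Zb/q)$ have linearly independent Bocksteins. Put $A=(\Zb/q)^m$, $w=(w_1,\dots,w_m)$, and $V'=V\times_wA$. Then
\[
\dim Z_R(V',\Fb_p)\leq|A|\Big(\dim Z_R(V,\Fb_p)-\frac{m}{q^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $L$ be a finite-dimensional $\Kb[A]$-module. A map $u:S\times V\to L$ extends uniquely to $F\times V$ so that
\begin{equation}\label{E-twisted}
u(fg,v)=w(g,v)\cdot u(f,gv)+u(g,v).
\end{equation}
Let $Z(L)$ be the space of those $u$ which vanish on $\cC$. The functor $Z$ is additive and left exact. For the regular module $\Kb^A$, with $(b\cdot\phi)(a)=\phi(a+b)$, we have $Z(\Kb^A)=Z_R(V',\Kb)$. Put $z=\dim Z_R(V,\Fb_p)$. We first find a $q$-dimensional module $L$ with $\dim Z(L)\leq qz-m/q$.

Choose integral lifts $\tilde w_i$ and write $\tilde w_i|_\cC=qy_i$. For $a\in\Kb^m$ set
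\[
\chi_a(f,v)=\prod_{i=1}^m(1+a_i\tau)^{\tilde w_i(f,v)}\in\Kb[[\tau]].
\]
Let $\Lambda=\Kb[\tau]/(\tau^q)$. Since $(1+a_i\tau)^q=1+a_i^q\tau^q$, we can make $\Lambda$ into a $\Kb[A]$-module $\Lambda_a$ by letting the $i$th generator of $A$ act as $1+a_i\tau$. Then $w(f,v)$ acts as $\chi_a(f,v)$.

The space $Z(\Lambda_a)$ is the kernel of the $\Lambda$-linear evaluation map $J_a:\Lambda^{S\times V}\to\Lambda^\cC$. The entries of $J_a$ are signed sums of values of $\chi_a$. As functions of $a$ they lie in the ring
\[
\mathcal{O}=\Big\{\sum_{j<q}\phi_j(a)\tau^j:\phi_j\text{ is a homogeneous polynomial of degree }j\Big\},
\]
and $J_a\equiv J_0$ modulo $\tau$.

Because $\chi_a(fg,v)=\chi_a(f,gv)\chi_a(g,v)$, the reduction $u_a$ of $(\chi_a-1)/\tau$ modulo $\tau^q$ satisfies \eqref{E-twisted}. It is polynomial in $a$, and $u_0=0$. On $\cC$ we have $\chi_a=\prod_i(1+a_i^q\tau^q)^{y_i}$, and therefore
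\begin{equation}\label{E-taut}
J_au_a=\tau^{q-1}\sum_{i=1}^m a_i^qy_i .
\end{equation}

After changing bases over $\Fb_p$ we may write
\[
J_a=\begin{pmatrix}P&Q\\T&U\end{pmatrix},\qquad P\equiv I,\quad Q,T,U\equiv0\pmod\tau ,
\]
where the second block column has width $z$. The Schur complement $M_a=U-TP^{-1}Q$ has entries in $\mathcal{O}$, and $\ker M_a\cong\ker J_a$. Let a double prime denote the second block of a vector. Since $\tau^{q-1}T=0$, equation \eqref{E-taut} gives
\[
M_au_a''=\tau^{q-1}\sum_{i=1}^m a_i^qy_i'' .
\]
The vectors $y_i''$ represent the Bocksteins $\beta(w_i)$, so the right side is nonzero whenever $a\neq0$. Regarded as a matrix over $\Kb$, the map $M_a$ has $qz$ columns, and its entries are polynomials of degree less than $q$. By Lemma~\ref{L-poly} there is an $a$ for which
\[
\dim Z(\Lambda_a)\leq qz-m/q .
\]

The module $\Lambda_a\otimes\Kb^A$ is a direct sum of $q$ copies of $\Kb^A$. Since $A$ is a $p$-group, all $|A|$ composition factors of $\Kb^A$ are trivial, and so $\Lambda_a\otimes\Kb^A$ also has a filtration with $|A|$ quotients isomorphic to $\Lambda_a$. By left exactness,
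\[
q\dim Z(\Kb^A)\leq|A|\dim Z(\Lambda_a)\leq|A|(qz-m/q).\qedhere
\]
\end{proof}

\subsection{Nearly optimal approximations}

The Bocksteins needed to apply Lemma~\ref{L-cover} will come from the following estimate.

\begin{lemma}\label{L-upper}
Let $\gamma>1+\betti(G)$. There are a finite set $R\subseteq N$ and a constant $C$ such that, for every sofic approximation sequence $\{V_k\}$, all large $k$, and all $j\geq1$,
\[
\log_p|Z_R(V_k,\Zb/p^j)|\leq(j\gamma+C)|V_k| .
\]
\end{lemma}

\begin{proof}
The map $w\mapsto(w(r,\cdot))_{r\in R}$ is given by a matrix $D_R$ over $\Zb F$, formed from the Fox derivatives of the words in $R$. As $R$ increases to $N$, the kernel of $D_R$ on $\ell^2(G)^S$ decreases to the space of $1$-cocycles from $G$ to $\ell^2(G)$. This space has von Neumann dimension $1+\betti(G)$ \cite{PetTho11}. Fix an $R$ for which the kernel has dimension less than $\gamma$.

By weak convergence of the spectral measures of $D_R^*D_R$, the upper limit of the normalized dimensions of the kernels of $D_R$ on $\Qb^{S\times V_k}$ is less than $\gamma$. The space $Z_R(V_k,\Qb)$ is defined by all but $o(|V_k|)$ of the same equations. Hence $\dim Z_R(V_k,\Qb)\leq\gamma|V_k|$ for large $k$.

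Let $\ell\geq1$ bound the lengths of the words in $R$. The integer matrix defining $Z_R(V_k,\cdot)$ has $|S||V_k|$ columns, and its rows have $\ell^1$-norm at most $\ell$. The product of its nonzero elementary divisors divides a nonzero minor, and so is at most $\ell^{|S||V_k|}$. The Smith normal form now gives the estimate with $C=|S|\log_p\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-few}]
We consider only sofic approximation sequences $\Pi=\{V_k\}$ for which all of the limits
\[
e_j^R(\Pi)=\lim_k\frac{\log_p|Z_R(V_k,\Zb/p^j)|}{|V_k|}
\]
exist. Every sequence has a subsequence of this kind. The limits decrease as $R$ grows. Put $e_j(\Pi)=\inf_Re_j^R(\Pi)$ and $e^*=\inf_\Pi e_1(\Pi)$. It suffices to show that $e^*\leq1+\betti(G)$.

Suppose instead that $e^*-3\eps>1+\betti(G)$ for some $\eps>0$. By Lemma~\ref{L-upper} there is an $n\geq2$ such that $e_n(\Pi)\leq n(e^*-2\eps)$ for every $\Pi$. Having fixed $n$, choose a $\Pi$ with $e_1(\Pi)<e^*+\eps p^{-2n}$, and drop it from the notation. We have
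\[
\sum_{j=1}^{n-1}(e_j+e_1-e_{j+1})=ne_1-e_n\geq2n\eps ,
\]
so that $e_j+e_1-e_{j+1}>2\eps$ for some $j<n$. Put $q=p^j$. Choose $R$ such that
\[
e_1^R<e^*+\eps p^{-2n}\qquad\text{and}\qquad e_{j+1}^R<e_{j+1}+\eps .
\]
Then choose finite sets $R_k\supseteq R$ which increase to $N$ slowly enough that
\[
\liminf_k|V_k|^{-1}\log_p|Z_{R_k}(V_k,\Zb/q)|\geq e_j .
\]

Let $m_k$ be the dimension of the image of the subgroup $Z_{R_k}(V_k,\Zb/q)$ under the Bockstein map associated with $R$. By \eqref{E-kernel},
\[
\liminf_k\frac{m_k}{|V_k|}\geq e_j+e_1^R-e_{j+1}^R>\eps .
\]
Take $m_k$ elements of $Z_{R_k}(V_k,\Zb/q)$ with independent Bocksteins, and let $V_k'$ be the cover which they define. An element of $R_k$ fixes the same proportion of points in $V_k'$ as in $V_k$, and no element of $F$ fixes a larger proportion. Thus $\{V_k'\}$ is a sofic approximation sequence. By Lemma~\ref{L-cover},
\[
\limsup_k\frac{\dim Z_R(V_k',\Fb_p)}{|V_k'|}\leq e_1^R-\frac{\eps}{q^2}<e^* ,
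\]
which contradicts the definition of $e^*$.
\end{proof}

\section{Bernoulli cocycles and orbit equivalence}\label{S-Bernoulli}

We now prove Theorems~\ref{T-A} and \ref{T-B}. In this section $G\acts(X,\mu)$ is a Bernoulli action. For a cocycle $\kappa:G\times X\to H$ we write
\[
\psi_t(g)=\mu^t\{(x,y):\kappa(g,x)\neq\kappa(g,y)\},\qquad\eps(t)=\sum_{s\in S}\psi_t(s).
\]
By (R1), $\eps(t)\to0$ as $t\to0$.

\subsection{A criterion for untwisting}

The following is a version of Popa's deformation argument \cite{Pop07}, see also \cite{Fur07}. We use resampling as the deformation so as to allow atomic bases.

\begin{lemma}\label{L-criterion}
If $\sup_{g\in G}\psi_{1/n}(g)<1/2$ for some integer $n\geq1$, then $\kappa$ untwists.
\end{lemma}

\begin{proof}
Give $X\times X\times H$ the product of $\mu^{1/n}$ and counting measure, and let $G$ act by
\[
g(x,y,h)=(gx,gy,\kappa(g,x)h\kappa(g,y)^{-1}).
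\]
Let $\xi$ be the indicator function of $X\times X\times\{e\}$, so that $\langle g\xi,\xi\rangle=1-\psi_{1/n}(g)$. The vector $\eta$ of least norm in the closed convex hull of $G\xi$ is invariant. It is nonnegative, satisfies $\sum_h\eta(x,y,h)\leq1$ a.e., and has $\langle\eta,\xi\rangle>1/2$. The set of $(x,y)$ such that $\eta(x,y,h)>1/2$ for some $h$ is thus invariant and nonnull, and hence conull. This $h$ is unique, and it defines an intertwiner $\sigma_0(x,y)$ of $\kappa(\cdot,x)$ and $\kappa(\cdot,y)$ with respect to $\mu^{1/n}$.

Now let $x,y\in X$ and $\omega\in\{1,\dots,n\}^G$ be independent, with $\omega$ uniform. For $0\leq j\leq n$ let $x^j_g$ be $y_g$ if $\omega_g\leq j$ and $x_g$ otherwise. Each pair $(x^{j-1},x^j)$ has law $\mu^{1/n}$. The product $\sigma_0(x^0,x^1)\cdots\sigma_0(x^{n-1},x^n)$ intertwines $\kappa(\cdot,x)$ and $\kappa(\cdot,y)$. By Lemma~\ref{L-mixing} it is a function $\sigma(x,y)$ on $(X\times X,\mu\times\mu)$.

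By the same lemma, $\sigma(x,y)\sigma(y,z)$ does not depend on $y$. Fixing a generic $z$ we obtain $\sigma(x,y)=b(x)b'(y)^{-1}$ for some measurable $b,b':X\to H$. The intertwining relation becomes
\[
b(gx)^{-1}\kappa(g,x)b(x)=b'(gy)^{-1}\kappa(g,y)b'(y)
\]
for $(\mu\times\mu)$-a.e.\ $(x,y)$. The left side is therefore a.e.\ constant for each $g$.
\end{proof}

\subsection{Cyclic targets}

For the rest of the section $G$ is nonamenable and sofic, and $\betti(G)=0$.

\begin{proposition}\label{P-cyclic}
Let $\kappa:G\times X\to\Fb_p$ be a cocycle. Then $\psi_t(g)\leq16\eps(t)/\lambda_0$ for all $t$ and $g$. In particular $\kappa$ untwists.
\end{proposition}

Fix a lift $\hat g\in F$ of each $g\in G$. For a finite $F$-set $V$, a labelling $\xi\in X_0^V$, and $v\in V$, define $\xi_v\in X$ by $(\xi_v)_g=\xi(\hat g^{-1}v)$. Suppose that $\xi$ is i.i.d.\ with law $\mu_0$, and fix $f\in F$ and a finite set of coordinates. If $V$ is a good enough approximation, then for most $v$ the point $\xi_v$ has law $\mu$ on those coordinates and $\xi_{fv}$ agrees there with $f\xi_v$. Below, $v$ is uniform in $V$ and independent of the labels.

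\begin{lemma}\label{L-model}
There are a sofic approximation sequence $\{V_k\}$ and measurable maps $\xi\mapsto w_k^\xi$ from $X_0^{V_k}$ to $\Fb_p^{S\times V_k}$ such that, for i.i.d.\ $\xi$,
\begin{enumerate}
\item $\Pb(w_k^\xi(f,v)\neq\phi(\xi_v))\to\mu\{x:\kappa(f,x)\neq\phi(x)\}$ for every $f\in F$ and every cylinder function $\phi:X\to\Fb_p$,
\item the class of $w_k^\xi$ modulo coboundaries has Shannon entropy $o(|V_k|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta(\delta)$ be the maximum entropy of an $\Fb_p$-valued variable which is nonzero with probability at most $\delta$. The function $\theta$ is concave and tends to $0$ with $\delta$.

Fix $k$. By Theorem~\ref{T-few} there are a finite set $R\subseteq N$ and arbitrarily good approximations $V$ with $\dim Z_R(V,\Fb_p)\leq(1+1/k)|V|$. Choose $0<\delta<1/k$ such that $\sum_{r\in R}\theta(2|r|\delta)<1/k$, where $|r|$ is word length. For $s\in S$ choose a cylinder function $\phi_s$ which agrees with $\kappa(s,\cdot)$ off a set of measure $\delta$. Put $w^\xi(s,v)=\phi_s(\xi_v)$.

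Extending the $\phi_s$ by the cocycle identity gives cylinder functions $\phi_f$ for $f\in F$, and $\phi_f$ agrees with $\kappa(f,\cdot)$ off a set of measure $|f|\delta$. As $V$ improves, the probability that $w^\xi(f,v)=\phi_f(\xi_v)$ tends to one. So if we take for $V_k$ a good enough $V$ and set $w_k^\xi=w^\xi$, then (i) holds.

We may also arrange that $\Pb(w^\xi(r,v)\neq0)\leq2|r|\delta$ for $r\in R$, and that the coboundaries have dimension at least $(1-1/k)|V|$. By subadditivity and concavity, the restriction of $w^\xi$ to $\cC_R(V)$ has entropy at most $|V|/k$. This restriction determines $w^\xi$ modulo $Z_R(V,\Fb_p)$, in which the coboundaries have codimension at most $2|V|/k$. The class of $w^\xi$ thus has entropy at most $(1+2\log p)|V|/k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-cyclic}]
Work on $V=V_k$ from Lemma~\ref{L-model}, with asymptotic notation referring to $k\to\infty$. Let $(\xi,\xi')$ be a $t$-resampled pair of labellings of $V$, and put $w=w_k^\xi-w_k^{\xi'}$. By the lemma, $\Eb|\supp w|\leq(\eps(t)+o(1))|V|$, where the support is taken in $S\times V$, and the class $Y$ of $w$ has entropy $o(|V|)$.

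Choose in each class $Y$ a cochain $w_Y$ of smallest support. Write $w=w_Y+\nabla u$, where $u:V\to\Fb_p$ is chosen as a function of $w$. Then $|\supp\nabla u|\leq2|\supp w|$.

We next show that $u$ is nearly determined by a variable of small entropy. Let $\mathbf u:V\to\Rb^p$ send $v$ to the standard basis vector indexed by $u(v)$. With respect to the normalized inner product,
\[
\Eb\langle\Delta\mathbf u,\mathbf u\rangle=\frac{2}{|V|}\Eb|\supp\nabla u|\leq4\eps(t)+o(1).
\]
Let $P$ be the spectral projection of $\Delta$ for the interval $[0,\lambda_0]$. Then
\[
\Eb\|\mathbf u-P\mathbf u\|^2\leq4\eps(t)/\lambda_0+o(1).
\]
By (R3) and the convergence of spectral measures, $P$ has rank $o(|V|)$. The unit ball of its range therefore has an $o(1)$-net of cardinality $e^{o(|V|)}$. Let $Y'$ be a point of this net nearest to $P\mathbf u$, and let $\hat u(v)$ be the index of a basis vector nearest to $Y'(v)$. If $\hat u(v)\neq u(v)$ then $|Y'(v)-\mathbf u(v)|^2\geq1/2$. Hence $\Pb(\hat u(v)\neq u(v))\leq8\eps(t)/\lambda_0+o(1)$.

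Fix $f\in F$ and put $\hat w(v)=w_Y(f,v)+\hat u(fv)-\hat u(v)$. For each $v$ this is a function of $(Y,Y')$, and $\mathrm H(Y,Y')=o(|V|)$. Moreover
\begin{equation}\label{E-predict}
\Pb(w(f,v)\neq\hat w(v))\leq16\eps(t)/\lambda_0+o(1).
\end{equation}

Let $\delta>0$, and let $\phi$ be a cylinder function which agrees with $\kappa(f,\cdot)$ off a set of measure $\delta$. Put $U_v=\phi(\xi_v)-\phi(\xi'_v)$. Each $U_v$ involves the labels at boundedly many points, and each point is involved in boundedly many $U_v$. We can thus split $V$ into $M$ sets, with $M$ independent of $k$, on each of which the $U_v$ are independent. It follows that
\[
\sum_{v\in V}\mathrm I(U_v;Y,Y')\leq M\,\mathrm H(Y,Y')=o(|V|).
\]
By Pinsker's inequality the joint law of $U_v$ and $\hat w(v)$ is, on average over $v$, within $o(1)$ of the product of its marginals. Together with (R2) this gives
\[
\Pb(U_v=\hat w(v))\leq\mu^t\{\phi(x)=\phi(y)\}+o(1)\leq1-\psi_t(f)+2\delta+o(1).
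\]
On the other hand $\Pb(U_v\neq w(f,v))\leq2\delta+o(1)$ by Lemma~\ref{L-model}(i). Comparing with \eqref{E-predict} we get $\psi_t(f)\leq16\eps(t)/\lambda_0+4\delta$. As $\delta$ is arbitrary the estimate follows, and Lemma~\ref{L-criterion} then shows that $\kappa$ untwists.
\end{proof}

\subsection{Proofs of Theorems~\ref{T-A} and \ref{T-B}}\label{SS-proofs}

\begin{proof}[Proof of Theorem~\ref{T-A}]
Let $\kappa:G\times X\to H$ be a cocycle. Suppose first that $H$ is finite and solvable. We argue by induction on $|H|$, for all $G$ and all Bernoulli actions at once. If $H$ is nontrivial it has a normal subgroup $L$ of prime index. By Proposition~\ref{P-cyclic}, after passing to a cohomologous cocycle we may assume that $\kappa$ modulo $L$ is a homomorphism $G\to H/L$.

The kernel $G_0$ of this homomorphism has finite index. It is therefore finitely generated, nonamenable, and sofic, with $\betti(G_0)=0$, and its action on $X$ is Bernoulli. The restriction of $\kappa$ to $G_0$ takes values in $L$. By induction we may assume that this restriction is a homomorphism $\rho$. For $g\in G$ and $g_0\in G_0$ the cocycle identity gives
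\[
\kappa(g,g_0x)=\rho(gg_0g^{-1})\kappa(g,x)\rho(g_0)^{-1}.
\]
Thus $\kappa(g,\cdot)$ intertwines two homomorphisms of $G_0$. By Lemma~\ref{L-mixing}, with $Z$ a point, it is a.e.\ constant. This completes the finite case.

Now let $H$ be residually finite-solvable. Choose $n$ such that $\eps(t)<0.09\lambda_0$ for all $t\leq1/n$. Let $L$ be a normal subgroup with $H/L$ finite and solvable. By the first case there are a homomorphism $\rho:G\to H/L$ and a map $b:X\to H/L$ with
\[
\kappa(g,x)L=b(gx)\rho(g)b(x)^{-1}.
\]
Put $A=\{(x,y):b(x)=b(y)\}$. If $\kappa(s,x)=\kappa(s,y)$, then $(x,y)\in A$ if and only if $(sx,sy)\in A$. By (R3),
\[
\mu^t(A)(1-\mu^t(A))\leq\eps(t)/\lambda_0<0.09\qquad(0\leq t\leq1/n).
\]
Since $\mu^t(A)$ is continuous in $t$ and equals $1$ at $t=0$, we get $\mu^{1/n}(A)>0.9$. On $A\cap g^{-1}A$ we have $\kappa(g,x)L=\kappa(g,y)L$, and so this equality has $\mu^{1/n}$-probability at least $0.8$ for every $g\in G$.

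The integer $n$ does not depend on $L$. Letting $L$ run through a decreasing sequence with trivial intersection, we obtain $\psi_{1/n}(g)\leq0.2$ for all $g$. Lemma~\ref{L-criterion} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-B}]
(i) The deduction is the standard one \cite{Pop07}. By Theorem~\ref{T-A}, the orbit equivalence cocycle has the form $\kappa(g,x)=b(gx)\rho(g)b(x)^{-1}$. The map $\Theta(x)=b(x)^{-1}x$ preserves each orbit and satisfies $\Theta(gx)=\rho(g)\Theta(x)$. By freeness its nonempty fibres are the orbits of $\ker\rho$.

Since $\Theta$ is piecewise given by elements of $H$, the measure $\Theta_*\mu$ has density $y\mapsto|\Theta^{-1}(y)|$. Hence $\ker\rho$ is finite, and the $\rho(G)$-invariant set $\Theta(X)$ has measure $1/|\ker\rho|$. If the action of $H$ is mixing then this set is conull, because $\rho(G)$ is infinite. So under either hypothesis $\rho$ is injective and $\Theta$ is a measure isomorphism. For $h\in H$ and a.e.\ $x$ we then have $h\Theta(x)=\Theta(gx)$ for some $g\in G$, so that $h=\rho(g)$. Thus $\rho$ is an isomorphism.

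(ii) Bernoulli actions are mixing, and composing one with an automorphism of $G$ does not change its conjugacy class. By (i), orbit equivalent Bernoulli actions are therefore conjugate, and so have the same base entropy \cite{Bow10,KerLi11}. Conversely, Bernoulli actions with the same base entropy are conjugate \cite{Sew22}.
\end{proof}

\section{Property (T) and Shannon orbit equivalence}\label{S-T}

This last section is given over to Theorem~\ref{T-C}. We assume that $G$ is sofic with property (T) and that $H$ is residually finite, and we put $S^\pm=S\cup S^{-1}$. Let $T$ be the Markov operator of the lazy simple random walk on $G$. By property (T) there is a $\theta<1$ such that, in every unitary representation, $T^i$ is within $\theta^i$ in norm of the projection onto the invariant vectors. We write $\cI$ for the $\sigma$-algebra of invariant sets of an action.

Fix a nonprincipal ultrafilter $\cU$ on $\mathbb N$. For a sofic approximation sequence $\{V_k\}$, the ultraproduct $\bV$ with its Loeb measure $\m$ carries a free measure-preserving action of $G$. Up to null sets, each measurable subset of $\bV$ is the ultraproduct of subsets of the $V_k$, and each measurable function from $\bV$ to a countable set is the limit of functions on the $V_k$.

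\subsection{Indivisible random sets}

The {\it law} of a measurable subset $W$ of a p.m.p.\ $G$-space is the distribution of the random set $\{g\in G:gv\in W\}$. For such a law $\omega$ let $d(\omega)$ be the measure of $W$, let $\partial(\omega)$ be the sum over $s\in S^\pm$ of the measures of $W\setminus s^{-1}W$, and put $r(\omega)=\partial(\omega)/d(\omega)$.

Call $\omega$ {\it sofic} if it is the weak$^*$ limit of the empirical laws of subsets $W_k\subseteq V_k$ along some sofic approximation sequence. Independent site percolation is sofic. We record three closure properties.
\begin{enumerate}
\item Weak$^*$ limits of sofic laws are sofic, by a diagonal argument.
\item The union of two independent random sets with sofic laws has a sofic law, as one sees from the product of the approximations.
\item The law of a subset of $\bV$, conditioned on a nonnull invariant set, is sofic. Indeed the invariant set is represented by almost invariant subsets of the $V_k$. We restrict to these, complete the generators to permutations, and pass to a subsequence.
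\end{enumerate}
By (i) and (iii), almost every ergodic component of a sofic law is sofic.

\begin{definition}
An ergodic sofic law $\omega$ with $d(\omega)>0$ is {\it divisible} if there is an ergodic sofic law $\omega'$ such that $\frac18d(\omega)\leq d(\omega')\leq\frac78d(\omega)$ and $r(\omega')\leq r(\omega)$.
\end{definition}

The next lemma is an extremal form of the thinning and doubling argument of \cite{HutPet20}.

\begin{lemma}\label{L-indivisible}
For every $0<\delta<1/2$ there is an ergodic sofic law $\omega$ with $0<d(\omega)\leq2\delta$ which is not divisible.
\end{lemma}

\begin{proof}
Let $r^*$ be the infimum of $r(\omega)$ over ergodic sofic laws with $\delta/8\leq d(\omega)\leq\delta$. By property (T), $r^*>0$. Choose such an $\omega$ with $(1-\delta/16)r(\omega)<r^*$, and write $d=d(\omega)$.

The law $\omega_2$ of the union of two independent copies satisfies $d(\omega_2)=d(2-d)$ and $\partial(\omega_2)\leq2(1-d)\partial(\omega)$. Hence $r(\omega_2)\leq(1-d/2)r(\omega)<r^*$. As both copies are ergodic, almost every ergodic component of $\omega_2$ has density in $[d,2d]$. There is thus an ergodic sofic law with density in $[\delta/8,2\delta]$ and $r<r^*$.

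If the lemma were false, we could divide this law repeatedly, stopping as soon as its density is at most $\delta$. The result would have density at least $\delta/8$ and $r<r^*$, a contradiction.
\end{proof}

\begin{lemma}\label{L-agree}
Let $W\subseteq\bV$ have a law $\omega$ which is ergodic and not divisible, with $d=d(\omega)>0$. Let $c,c':G\times\bV\to H$ be cocycles which agree on $S^\pm\times W$. Then there is a measurable $W'\subseteq W$ such that $\Eb(1_{W'}\mid\cI)\geq d/2$ and $c(g,v)=c'(g,v)$ for all $g\in G$ and a.e.\ $v\in W'\cap g^{-1}W'$.
\end{lemma}

\begin{proof}
Let $G$ act on $\bV\times H$ by $g(v,h)=(gv,c(g,v)hc'(g,v)^{-1})$. Let $\xi$ be the indicator function of $W\times\{e\}$, and let $\eta=\lim_iT^i\xi$ be its projection onto the invariant vectors. Then $\eta\geq0$. Since $T^i1_W\to d$, Fatou's lemma gives $\sum_h\eta(v,h)\leq d$ a.e.

We claim that the invariant set $B=\{v:\max_h\eta(v,h)\leq d/2\}$ is null. Suppose not. Give $\Omega=B\times\{\pm1\}^H$ the product of the normalized Loeb measure and the uniform product measure. Let $G$ act by $g(v,\zeta)=(gv,\zeta')$, where $\zeta'(c(g,v)hc'(g,v)^{-1})=\zeta(h)$. Put
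\[
W^\pm=\{(v,\zeta)\in\Omega:v\in W,\ \zeta(e)=\pm1\}.
\]

The laws of $W^+$ and $W^-$ are sofic. To see this, perform the same construction with a finite quotient $Q$ in place of $H$. The cocycles then take finitely many values, so that the skew product $\bV\times\{\pm1\}^Q$ is the ultraproduct of finite covers of the $V_k$. The resulting laws are sofic by (iii). The pattern of $W^\pm$ on a finite set $E\subseteq G$ involves $\zeta$ only at the points $c(g,v)^{-1}c'(g,v)$ for $g\in E$. By residual finiteness the laws for suitable quotients $Q$ therefore converge to those for $H$.

The map sending $\phi\in L^2(B\times H)$ to $(v,\zeta)\mapsto\sum_h\phi(v,h)\zeta(h)$ is an equivariant isometry into $L^2(\Omega)$. Hence
\[
\Eb(1_{W^+}-1_{W^-}\mid\cI)=\sum_h\eta(v,h)\zeta(h).
\]
On $B$ we have $\sum_h\eta(v,h)^2\leq d^2/2$, so this function has absolute value at most $3d/4$ on a nonnull invariant set. The conditional densities of $W^+$ and $W^-$ sum to $d$, and so on that set both lie in $[d/8,7d/8]$.

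Because $c$ and $c'$ agree on $S^\pm\times W$, the sign $\zeta(e)$ does not change when a generator is applied at a point of $W$. The conditional boundary measures of $W^+$ and $W^-$ thus sum to $\partial(\omega)$. In each ergodic component one of the two sets therefore has boundary ratio at most $r(\omega)$. This shows that $\omega$ is divisible, and the claim is proved.

So for a.e.\ $v$ there is exactly one $h$ with $\eta(v,h)>d/2$. Put $W'=\{v\in W:\eta(v,e)>d/2\}$. If $v,gv\in W'$ then $\eta(gv,c(g,v)c'(g,v)^{-1})=\eta(v,e)>d/2$, and uniqueness gives $c(g,v)=c'(g,v)$. Finally, given $A\in\cI$, let $\chi$ be the indicator function of the invariant set $\{(v,h):v\in A,\ \eta(v,h)>d/2\}$. Then
\[
\m(W'\cap A)=\langle\xi,\chi\rangle=\langle\eta,\chi\rangle\geq\tfrac d2\,\m(A).\qedhere
\]
\end{proof}

\subsection{Transferring microstates}

We will keep the values of a microstate on a sparse set and extend them using the action of $H$, as in \cite[Section~4]{KerLi20}.

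\begin{proof}[Proof of Theorem~\ref{T-C}]
Identify $Y$ with $X$. By taking the spectrum of a suitable separable C$^*$-algebra, we may assume that $(X,\rho)$ is a compact metric space on which both groups act continuously, and that for each $g$ the level sets of $\kappa(g,\cdot)$ agree up to null sets with disjoint clopen sets. We take $\kappa(g,\cdot)$ to be constant on these clopen sets. Let $P_1,P_2,\dots$ be the nonnull clopen sets corresponding to the values of $(\kappa(s,\cdot))_{s\in S^\pm}$, and put $l_i=-\log\mu(P_i)$. The Shannon condition gives $\sum_i\mu(P_i)l_i<\infty$.

Let $a<\hinf_\mu(G\acts X)$ be real and let $\eps>0$. Choose $n$ with $\sum_{i>n}\mu(P_i)l_i<\eps$. By Lemma~\ref{L-indivisible} there is an ergodic sofic law which is not divisible and whose density $d>0$ satisfies $d\max\{1,l_1,\dots,l_n\}<\eps$. Realize it by sets $W_k\subseteq V_k$, and let $W\subseteq\bV$ be their ultraproduct. The entropy with respect to $\{V_k\}$ exceeds $a$. So we may assume, having first passed to a subsequence, that there is an admissible sequence of $(\rho_2,\eps_0)$-separated sets $\Phi_k$ with $|\Phi_k|\geq e^{a|V_k|}$, for some $\eps_0>0$.

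Each sequence $\varphi_k\in\Phi_k$ has as its limit along $\cU$ a measure-preserving $G$-equivariant map $\varphi:\bV\to X$. Write $\kappa_\varphi(g,v)=\kappa(g,\varphi(v))$.

\medskip
{\it Step 1: agreement on $W$.} Let $n_k\to\infty$. For $x\in X$ let $\alpha_k(x)=i$ if $x\in P_i$ with $i\leq n_k$, and let $\alpha_k(x)=1$ otherwise. If $n_k$ grows slowly enough, admissibility gives
\[
\sum_{v\in W_k}l_{\alpha_k(\varphi_k(v))}\leq2\eps|V_k|
\]
for all large $k$ and all $\varphi_k\in\Phi_k$. The sum of $\prod_{v\in W_k}\mu(P_{\alpha(v)})$ over all patterns $\alpha$ on $W_k$ is one. Hence at most $e^{2\eps|V_k|}$ patterns occur as $\alpha_k\circ\varphi_k|_{W_k}$. Replace $\Phi_k$ by a largest subset with a common pattern. Fix $\psi_k\in\Phi_k$, with limit $\psi$. Now $\kappa_\varphi$ and $\kappa_\psi$ agree a.e.\ on $S^\pm\times W$ for every limit $\varphi$.

\medskip
{\it Step 2: agreement along paths of arbitrary length.} Enumerate $F$ as $f_1,f_2,\dots$, let $B_i$ be the ball of radius $i$ in $F$, and put $\gamma_i=(2\theta^i/d)^2$. If $\Eb(1_{W'}\mid\cI)\geq d/2$ then $\m(B_iW')\geq1-\gamma_i$, since $T^i1_{W'}$ vanishes off $B_iW'$. For $\varphi_k\in\Phi_k$ and $D\subseteq W_k$ define
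\begin{align*}
E_k(\varphi_k,D)&=\sum_i2^{-i}\,\m\{v\in D\cap f_i^{-1}D:\kappa(f_i,\varphi_k(v))\neq\kappa(f_i,\psi_k(v))\}\\
&\qquad+\sum_i2^{-i}\max\{0,1-\gamma_i-\m(B_iD)\}.
\end{align*}
By Lemma~\ref{L-agree}, $\min_DE_k(\varphi_k,D)\to0$ along $\cU$ for every sequence $\varphi_k\in\Phi_k$.

There are $2^{|W_k|}$ choices of $D$. Shrinking $\Phi_k$ again, we may therefore assume that a single set $W_k'$ is a minimizer for all of its elements, and that $|\Phi_k|\geq e^{(a-3\eps)|V_k|}$ for large $k$. The ultraproduct $W'$ of the $W_k'$ meets almost every orbit. For every limit $\varphi$ and every $g\in G$ we have
\begin{equation}\label{E-agree}
\kappa_\varphi(g,v)=\kappa_\psi(g,v)\quad\text{for a.e.\ }v\in W'\cap g^{-1}W'.
\end{equation}

\medskip
{\it Step 3: microstates for $H$.} The formula $h*v=\lambda(h,\psi(v))v$ defines a free measure-preserving action of $H$ on $\bV$ with the same orbits as $G$. Each of its transformations is a limit of maps $V_k\to V_k$. Since the transformation is invertible, these maps can be corrected to permutations $\sigma_{k,h}$, and we take $\sigma_{k,e}$ to be the identity. The $\sigma_k$ form a sofic approximation of $H$ along $\cU$.

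If $v$ and $h*v$ both lie in $W'$, then \eqref{E-agree} gives $\varphi(h*v)=h\varphi(v)$. Thus $\varphi|_{W'}$ extends uniquely to an $H$-equivariant map $\tilde\varphi:\bV\to X$. The measure $\tilde\varphi_*\m$ is $H$-invariant. It is absolutely continuous with respect to $\mu$, because $\varphi_*(\m|_{W'})\leq\mu$ and the translates of $W'$ cover $\bV$ up to a null set. By ergodicity it equals $\mu$.

Choose a measurable $t:\bV\to H$ with $t(v)^{-1}*v\in W'$ a.e.\ and $t=e$ on $W'$. Represent it by maps $t_k:V_k\to H$ equal to $e$ on $W_k'$. For $\varphi_k\in\Phi_k$ put
\[
\tilde\varphi_k(v)=t_k(v)\,\varphi_k\big(\sigma_{k,t_k(v)}^{-1}v\big).
\]
For every sequence $\varphi_k\in\Phi_k$, the limit of $\tilde\varphi_k$ is $\tilde\varphi$. The sets $\tilde\Phi_k=\{\tilde\varphi_k:\varphi_k\in\Phi_k\}$ are therefore admissible along $\cU$ for the action of $H$.

It remains to check separation. There is an $\eps_1>0$ such that, for $\cU$-almost all $k$, any two distinct elements of $\Phi_k$ differ by at least $\eps_1$ at some point of $W_k'$. Otherwise we could choose two sequences at $\rho_2$-distance at least $\eps_0$ whose limits agree on $W'$. By equivariance these limits would agree almost everywhere, which is absurd. Since $\tilde\varphi_k=\varphi_k$ on $W_k'$, for those $k$ the set $\tilde\Phi_k$ is $(\rho_\infty,\eps_1)$-separated and has the same cardinality as $\Phi_k$.

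Passing to a subsequence and applying Section~\ref{SS-entropy}, we obtain $h_\mu(H\acts X)\geq a-3\eps$. As $a$ and $\eps$ were arbitrary, this proves the inequality. The last assertion of the theorem follows by exchanging the roles of the two actions.
\end{proof}

\end{document}
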